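\documentclass[a4paper,12pt]{article}
\usepackage[a4paper,width=160mm,top=25mm,bottom=30mm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}

\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\Ev}{\mathcal E}
\newcommand{\Cross}{\mathrm{Cross}}
\newcommand{\Cardy}{\mathrm{Cardy}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\renewcommand{\Re}{\operatorname{Re}}

\title{Density invariance for planar Voronoi percolation}
\author{Claude}
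\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the density invariance conjecture of Aizenman and of Benjamini and
Schramm for crossing probabilities in dimension two. On any Riemannian surface,
and for any measurable density of nuclei that is locally bounded above and
below, the crossing probabilities of critical Voronoi percolation converge to
Cardy's formula at high intensity. The convergence also holds conditionally on
the tiling.
\end{abstract}

\section*{Introduction}

A Voronoi percolation model is built from two pieces of geometric data: a
measure, from which the nuclei are sampled, and a metric, which determines their
cells. Aizenman~\cite{Aiz98} conjectured that the measure leaves no trace in the
scaling limit: a Poisson process of intensity $\lambda\rho(x)\,dx$, with $\rho$
continuous and positive, should produce the same limit as $\lambda\to\infty$ for
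every $\rho$. Benjamini and Schramm~\cite{BS98} made this conjecture for crossing
probabilities, and for densities that are only bounded above and below (see
also~\cite{Ben15}). It is known as \emph{density invariance}. They proved the
companion statement about the metric: if the measure is held fixed, a conformal
change of metric has no asymptotic effect on crossing probabilities.

For a constant density in the Euclidean plane, the critical probability is
$1/2$~\cite{BR06}, the box-crossing property holds~\cite{Tas16}, and crossing
probabilities conditioned on the tiling concentrate~\cite{AGMT16,Van25}. A recent
preprint of OpenAI~\cite{OAI26} proves that they converge to Cardy's formula, as
Smirnov~\cite{Smi01} had shown for the triangular lattice. Together
with~\cite{BS98}, this covers the densities $|\psi'|^2$ with $\psi$ conformal.
For other densities, and for curved surfaces, the limit has not to our knowledge
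been identified. Hansen and M\"uller~\cite{HM22} showed that the critical
probability in the hyperbolic plane tends to $1/2$ at high intensity, and
Li~\cite{Li26} used an identity from~\cite{OAI26} to bound connection
probabilities on general triangulations by electrical conductances.

It is not enough to observe that the model is almost homogeneous in small boxes.
The number of boxes that are pivotal for a crossing diverges as their size goes
to zero, so small local errors may add up. We pass from the local to the global
picture by a conservation law instead. On an irregular graph, Smirnov's argument
leaves an error term, which was isolated by Beffara~\cite{Bef08}.
In~\cite{OAI26} this term is expressed through a vector indexed by the
interfaces, whose squared norm is an explicit sum of local terms. We show that,
for a constant density, microscopic interfaces carry the whole of this norm.
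That statement concerns only the local limit of the tiling, so it remains true
for every density. Nothing is then left for the macroscopic interfaces, and the
error term vanishes.

Let $M$ be a smooth connected Riemannian surface. Let $\mu$ be a measure on $M$
with a measurable density that is bounded above and below by positive constants
on each compact set. Let $X$ be a Poisson process of intensity $\eps^{-2}\mu$,
and colour its Voronoi cells independently, black with probability $p$ and white
otherwise. A \emph{quad} is a Jordan domain $D\subset M$ with four boundary
points $x_1,\dots,x_4$ in cyclic order. We write $\Cross(D)$ for the event that a
black path in $\overline D$ joins the arcs $x_1x_2$ and $x_3x_4$. If $\Phi$ maps
$D$ conformally onto an equilateral triangle, with $x_1,x_3,x_4$ sent to the
vertices, we set
\[
  \Cardy(D)=\frac{|\Phi(x_2)-\Phi(x_1)|}{|\Phi(x_3)-\Phi(x_1)|}.
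\]

\begin{theorem}\label{thm:main}
Let $p=1/2$. For every quad $D$ in $M$,
\[
  \PP[\Cross(D)\mid X]\longrightarrow \Cardy(D)
  \quad\text{in probability as }\eps\to0 .
\]
In particular $\PP[\Cross(D)]$ converges, and its limit depends neither on $\mu$
nor on the choice of the metric within its conformal class.
\end{theorem}

Density invariance at the other values of $p$ follows by a sharp threshold
argument.

\begin{theorem}\label{thm:off}
For every quad $D$ in $M$, as $\eps\to0$, the probability $\PP[\Cross(D)]$ tends
to $1$ if $p>1/2$ and to $0$ if $p<1/2$.
\end{theorem}

\begin{description}
\item[Remark 1.] The proof relies on the preprint~\cite{OAI26}. We use its
orthogonality identity, its three fields $U,Q,V$, its device of closing a domain
by one exterior vertex, and its bulk transport theorem for a constant density.
The last of these is quoted without proof as Proposition~\ref{prop:transport}.
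The new ingredients are the two decoupling inequalities of
Section~\ref{sec:dec}, the identification of the transport constant and the
statement about microscopic interfaces in Section~\ref{sec:hom}, and the
transfer to a general density in Section~\ref{sec:main}.
\item[Remark 2.] The only properties of the inhomogeneous tiling that we need
are the three listed in Lemma~\ref{lem:geom}. We need no continuity of the
density, no rate of convergence, and no a priori crossing estimate for the
inhomogeneous model.
\item[Remark 3.] Aizenman stated his conjecture for the full scaling limit. We
treat crossing probabilities, and only in dimension two.
\end{description}

\section{Voronoi tilings and their interfaces}\label{sec:def}

\subsection{Definitions and notation}

\paragraph{General notation.}
We write $\tau=e^{2\pi i/3}$, and $\DD$ for the open unit disc. If $B$ is a
square, $sB$ is the concentric square that is $s$ times larger. The
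\emph{homogeneous model} is the one with $M=\CC$ and $\mu$ the Lebesgue measure.
Until Section~\ref{sec:off} we take $p=1/2$.

\paragraph{Tilings in a chart.}
Fix an isothermal chart of $M$ whose image contains $\overline\DD$. Lengths and
areas are the Euclidean ones of this chart, and $\rho$ is the density of $\mu$ in
it. We use the same letter for a nucleus and for its cell. A cell $v$ has
diameter $r_v$ and $n_v$ vertices, and we put $\ell_v=n_vr_v$. Let $\cG$ be the
event that every disc of radius $\eps\log(1/\eps)$, centred in a fixed compact
neighbourhood of $\overline\DD$, contains a nucleus. Then $\PP[\cG]\to1$.

\begin{lemma}\label{lem:geom}
For small $\eps$, the following holds in a fixed neighbourhood of
$\overline\DD$.
\begin{enumerate}[(i)]
\item Almost surely on $\cG$, the cells are closed topological discs and their
boundaries form a graph $\Gamma$ of degree three. Each edge is a smooth arc whose
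length is at most twice its diameter.
\item For every square $B$ of side at least $\eps$,
\[
 \EE\Big[\Big(\sum_{v\text{ meets }B}\ell_v^2\Big)^2;\,\cG\Big]\le C\vol(B)^2 .
\]
Moreover, $\max_v\ell_v\to0$ in probability.
\item For almost every $x\in\DD$, the image of the tiling under
$z\mapsto(z-x)/\eps$ can be coupled with a Euclidean Poisson--Voronoi tiling of
intensity $\rho(x)$ as follows. With probability tending to one, any given
bounded part of the latter appears in the former, with the same nuclei and
incidences, and with its vertices displaced by $o(1)$.
\end{enumerate}
In the homogeneous model, the bound in (ii) holds without $\cG$.
\end{lemma}

\begin{proof}
On $\cG$ the cells have diameter $O(\eps\log(1/\eps))$. Each is geodesically
star-shaped about its nucleus, and the radial geodesics are transverse to its
boundary. The gradient of $z\mapsto \mathrm{dist}(z,v)^2-\mathrm{dist}(z,v')^2$ is
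$2(\exp_z^{-1}v'-\exp_z^{-1}v)$, whose direction is uniformly close to that of
$v'-v$. This gives the statement about edges. At a point equidistant from three
nuclei, two such gradients are linearly independent, because three points of a
circle are never collinear. Such points are therefore isolated. As $\mu$ has a
density, almost surely none of them is at the same distance from a fourth
nucleus. This proves (i).

For (ii), by Minkowski's inequality we may assume that $B$ has side $\eps$. Let
$R\ge1$ be the least integer such that every disc of radius $R\eps$, centred
within distance $100R\eps$ of $B$, contains a nucleus. The lower bound on $\rho$
gives $\PP[R>k,\ \cG]\le Ce^{-ck^2}$. The cells meeting $B$ have diameter
$O(R\eps)$ and are determined by the nuclei within distance $O(R\eps)$. By the
upper bound on $\rho$, the number of these nuclei has bounded moments of all
orders. By Euler's formula, it bounds the number of vertices of these cells up to
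a constant factor. The moment bound follows. Summing it over squares of side
$\eps$ gives $\EE[\sum_v\ell_v^4;\cG]\le C\eps^2$.

For (iii), let $x$ be a Lebesgue point of $\rho$. Then
$\rho(x+\eps\,\cdot)\to\rho(x)$ in $L^1_{\rm loc}$, so the two point processes
can be coupled to agree on each bounded set with probability tending to one.
After rescaling, the squared distance converges in $C^1_{\rm loc}$ to a multiple
of the Euclidean one. The limiting nuclei are in general position, so each vertex
and each edge of their tiling is stable under this perturbation.
\end{proof}

\paragraph{Labels.}
Let $G$ be a finite plane graph with degrees at most three. Colour its faces by
fair coins, and let $\omega$ be the set of edges that separate the two colours.
Then $\omega$ is uniform in the set $\Ev(G)$ of even subgraphs of $G$, and is a
union of disjoint circuits. For a circuit $L$, write
$\pi(L)=\PP[L\subset\omega]$.

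Following~\cite{OAI26}, a \emph{label} is a pair $(L,K)$, where $L$ is a circuit
and $K$ is a connected component of the topological space $G\setminus L$. An open
edge with both ends on $L$ is a component by itself. For functions on labels we
set
\[
 \langle f,g\rangle=\sum_L\pi(L)\sum_K f(L,K)\overline{g(L,K)},
 \qquad \|f\|^2=\langle f,f\rangle .
\]
A subscript, as in $\|f\|_\cL$, restricts the sum to a family of circuits. The
subscripts $\le\delta$ and $>\delta$ refer to the diameter of $L$. When $G$ is
random, these quantities are conditional on $G$.

For an edge $e$, let $H_e(L,K)$ be $1$ if the interior of $e$ lies in $K$, and
$0$ otherwise. The edges at a vertex $t$ of degree three are denoted by
$e_{t,0},e_{t,1},e_{t,2}$, in counterclockwise order. We define
\[
  Z_t=\sum_{j=0}^2\tau^jH_{e_{t,j}} .
\]

\paragraph{Dipole fields.}
A \emph{dipole field} is a finitely supported family of complex numbers
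$f=(f_{t,j})$, indexed by the vertices $t$ of degree three and by
$j\in\{0,1,2\}$, such that $\sum_jf_{t,j}=0$ for each $t$. We put
$|f|^2=\sum|f_{t,j}|^2$. We also write $f$ for the function
$\sum f_{t,j}H_{e_{t,j}}$ on labels. A vertex $t$ contributes to $f(L,K)$ only if
it lies on $L$ and its third edge lies in $K$.

When $G$ is connected, the values $f(L,K)$ are \emph{local}: like $\pi(L)$, they
depend only on the faces that touch $L$. Indeed, the edges of $K$ that end on $L$
all lie on the boundary of the face of $K$ containing $L$. This boundary is
connected, and it runs along faces of $G$ that touch $L$.

The definitions apply equally to the infinite graph $\Gamma$ of the homogeneous
model, with $L$ ranging over finite circuits. We exhaust $\Gamma$ by finite graphs
bounded by circuits. By locality and Fatou's lemma, the upper bounds proved below
for finite graphs pass to the limit. So does the identity in
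Proposition~\ref{prop:orth}, since all interfaces are almost surely
finite~\cite{Tas16}.

\paragraph{The three fields.}
Let $t$ be a vertex of a Voronoi graph. Orient $e_{t,j}$ away from $t$, let $v$
and $v'$ be the nuclei on its left and on its right, and put $d_{t,j}=v'-v$.
These three vectors sum to zero, so there are unique $\alpha_t,\beta_t\in\CC$
with
\[
  d_{t,j}=\alpha_t\tau^j+\beta_t\bar\tau^j .
\]
For a function $\varphi$, define the dipole fields
\[
 U(\varphi)=\sum_t\varphi(t)\alpha_tZ_t,\qquad
 Q(\varphi)=\sum_t\varphi(t)\beta_t\overline{Z_t},\qquad
 V(\varphi)=U(\varphi)+Q(\varphi).
\]
These are the fields of~\cite[Section~2]{OAI26}, and we recall three facts about
the homogeneous model from there. First, $|\alpha_t|^2-|\beta_t|^2$ is $4/\sqrt3$
times the area of the Delaunay triangle dual to $t$. Second, if $K$ contains a
vertex, the triangles dual to the vertices of $K$ are bounded by a closed polygon,
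called the \emph{rim} of $(L,K)$. It has one side for each vertex of $L$ whose
third edge lies in $K$. Third, $V(1)=0$ on every label, because $V(1)$ is the sum
of the sides of the rim, or of two opposite vectors if $K$ is a single edge.

\subsection{External ingredients}

\paragraph{Defects and orthogonality.}
Let $G$ be connected, and let $S$ be a set of an even number of points of $G$.
Subdivide $G$ at these points. Exactly $|\Ev(G)|$ subgraphs have $S$ as their set
of odd vertices, and we write $\PP_S$ for the uniform measure on them. This is the
loop representation of Khristoforov and Smirnov~\cite{KS21}.

Given a circuit $L$, assign independent fair signs to the components of
$G\setminus L$. Let $\sigma(m)$ be the sign of the component of the point $m$,
with $\sigma=0$ on $L$, and let $\mathsf E$ be the average over the signs. If the
points of $S$ lie in the interiors of edges, then
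\begin{equation}\label{eq:sign}
  \PP_S[L\subset\omega]=\pi(L)\,\mathsf E\Big[\prod_{m\in S}\sigma(m)\Big].
\end{equation}
Indeed, $L$ can be completed to a subgraph with odd set $S$ if and only if $S$
avoids $L$ and has an even number of points in each component of $G\setminus L$.
In that case, the number of completions is the same as for $S=\emptyset$.

The next result is~\cite[Proposition~2.2]{OAI26}, where it is stated for duals of
triangulations. We need it for all graphs of degree at most three, and we recall
the proof, which is unchanged.

\begin{proposition}\label{prop:orth}
We have $\langle Z_t,Z_u\rangle=0$ for $t\ne u$. Moreover $\|Z_t\|^2\le3/4$, with
equality when the three faces at $t$ are distinct. Consequently, every dipole
field satisfies
\begin{equation}\label{eq:bessel}
  \|f\|^2\le|f|^2 .
\end{equation}
\end{proposition}

\begin{proof}
The quantity $\|Z_t\|^2$ is the probability that $t$ lies on $\omega$, which gives
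the second statement. For the first, we may assume that $G$ is connected. Choose
$m_j\in e_{t,j}$ close to $t$ and $n_k\in e_{u,k}$ close to $u$. Sample a subgraph
from $\PP_{\{t,u\}}$ and toggle the segments $tm_j$ and $un_k$. The result has law
$\PP_{\{m_j,n_k\}}$. Let $N_{jk}$ be its number of circuits. By~\eqref{eq:sign},
$\langle Z_t,Z_u\rangle$ is the expectation of $\sum_{j,k}\tau^{j-k}N_{jk}$.

If $t$ or $u$ has degree one in the sample, $N_{jk}$ depends on at most one index.
If both have degree three and exactly one path joins them, $N_{jk}$ is a function
of $j$ plus a function of $k$. If three paths join them, planarity gives
$N_{jk}=\text{const}+\mathbf 1\{j+k\equiv l \bmod 3\}$ for some $l$. In each case
the sum vanishes.

Finally, write $f_{t,j}=a_t\tau^j+b_t\bar\tau^j$. Then
$\|f\|^2\le\frac32\sum_t(|a_t|^2+|b_t|^2)=\frac12|f|^2$.
\end{proof}

\paragraph{Crossing estimates.}
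For a square $B$ and $R>2$, let $N(B,RB)$ be the maximal number of disjoint paths
in $\omega$ from $2B$ to the boundary of $RB$.

\begin{lemma}\label{lem:rsw}
In the homogeneous model there are $C,\eta>0$ and $R_0\ge10$ such that, for every
square $B$ and every $R\ge R_0$, with probability tending to one as $\eps\to0$,
\[
  \EE\big[9^{N(B,RB)}-1\mid X\big]\le CR^{-\eta}\le1 .
\]
\end{lemma}

\begin{proof}
By Tassion's box-crossing theorem~\cite{Tas16}, the probability of crossing a
rectangle of aspect ratio $4$ in the long direction is bounded below uniformly in
the scale. The variance of the same probability conditioned on $X$ tends to zero
(\cite{AGMT16}, in the form stated in~\cite[Theorem~1.3]{Van25}). Apply Harris'
inequality, given $X$, in well separated dyadic annuli. With probability tending
to one, the conditional probability $q$ that a chain of black cells joins $3B$ to
the boundary of $(R/2)B$ is at most $CR^{-\eta}$.

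Suppose that $N(B,RB)\ge2j-1$. The paths cut the annulus into sectors. Each path
has a black side, and each sector is adjacent to at most two paths. When the cells
are small, this gives $j$ disjoint black chains as above. The van den
Berg--Kesten inequality bounds the conditional probability of this event by
$q^j$, and it remains to sum $81^jq^j$ over $j\ge1$.
\end{proof}

\paragraph{Bulk transport.}
The following is the bulk transport theorem of~\cite{OAI26} for the full plane, in
the form stated in Section~1.3 of that paper.

\begin{proposition}[\cite{OAI26}]\label{prop:transport}
In the homogeneous model there are a constant $a\in\CC$ and a sequence
$\eps_n\to0$ with the following property. For every smooth compactly supported
$\varphi$ and every $r>0$, along this sequence,
\[
  \max\big|Q(\varphi)(L,K)-aV(\varphi)(L,K)\big|\longrightarrow0
  \quad\text{in probability}.
\]
The maximum is over the labels with $L\subset\omega$ whose rim is not contained in
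the $r$-neighbourhood of the support of $\varphi$.
\end{proposition}

In~\cite{OAI26} the test function is evaluated at the barycentre of the triangle
dual to $t$, and not at $t$. By~\eqref{eq:bessel} and Lemma~\ref{lem:geom}(ii),
this changes each field by a function with $\EE\|\cdot\|^2=O(\eps^2)$, so the
statement is unaffected. The value of $a$ is not determined in~\cite{OAI26}.

\subsection{Organization of the proof of Theorem~\ref{thm:main}}

Let $z_L$ be the barycentre of the vertices of a circuit $L$. In the homogeneous
model, define
\[
 \kappa_{\rm tot}=\frac34\,\EE\sum_{t\in[0,1]^2}|\beta_t|^2,\qquad
 \kappa_{\rm mic}=\EE\sum_{L:\,z_L\in[0,1]^2}\pi(L)\sum_K|Q(1)(L,K)|^2 .
\]
By scaling and stationarity, neither constant depends on the intensity. The first
is the squared norm of $Q$ per unit area. The second is the part of it that is
visible in the local limit. The proof has three steps.

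\begin{description}
\item[Step 1: decoupling.] In Section~\ref{sec:dec} we prove two versions
of~\eqref{eq:bessel}. One shows that a dipole field in a small box has little
norm on large circuits. The other shows that fields in distant boxes are rarely
large together.
\item[Step 2: the homogeneous model.] In Section~\ref{sec:hom} we strengthen
Proposition~\ref{prop:transport} to convergence in norm, show that $a=0$, and
deduce that $\kappa_{\rm mic}\ge\kappa_{\rm tot}$.
\item[Step 3: general densities.] In Section~\ref{sec:main} this inequality and
Fatou's lemma show that $Q$ is negligible on macroscopic circuits in the
inhomogeneous model. It follows that Smirnov's observable has a holomorphic
limit.
\end{description}

The letter $C$ denotes a finite constant that may change from line to line. It may
depend on the chart, on the bounds for $\rho$ and on the test function, but never
on $\eps$.

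\section{Decoupling of boxes}\label{sec:dec}

In this section $G$ is a fixed finite part of a Euclidean Voronoi graph, bounded by
a circuit, and only the colours are random. Let $B$ be a square and $B^+=RB$, with
$R\ge10$. We assume that $2B^+$ is covered by cells of $G$ whose diameters are
less than a tenth of the side of $B$. Let $W$ be the set of vertices of the cells
that meet $B$. It induces a connected graph, lies in the interior of $2B$, and
contains the neighbours of every vertex in $B$. We write $N=N(B,B^+)$.

\begin{lemma}\label{lem:one}
Let $f$ be a dipole field supported in $B$, and let $\cL$ be the family of
circuits that leave $B^+$. Then
\[
  \|f\|_\cL^2\le\EE\big[3^N-1\big]\,|f|^2 .
\]
\end{lemma}

\begin{proof}
We may restrict $\cL$ to the circuits that meet $W$. Write $f=\sum_ef_eH_e$; only
edges with both ends in $W$ occur. Choose two distinct points $m_e,n_e$ inside each
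such edge. By~\eqref{eq:sign},
\begin{equation}\label{eq:expand}
  \|f\|_\cL^2=\sum_{e,e'}f_e\overline{f_{e'}}\sum_{L\in\cL}\PP_S[L\subset\omega],
  \qquad S=\{m_e,n_{e'}\}.
\end{equation}

Remove from $\omega$ the vertices of $W$ and the edges between them. Let $\xi$ be
the union of the remaining components that leave $B^+$. It consists of circuits,
and of $k$ open arcs whose ends are in $W$. Each arc crosses the annulus twice, so
$2k\le N$. Let $G_\xi$ be the graph induced by the vertices of $B^+$ that are not
on $\xi$. A configuration with a given value of $\xi$ is the union of $\xi$ and of
an arbitrary subgraph of $G_\xi$ whose odd set is the sum, modulo two, of $S$ and
of the ends of the arcs. Since $W$ is connected, there are exactly $|\Ev(G_\xi)|$
such subgraphs. Hence \emph{the law of $\xi$ under $\PP_S$ is the same as under
$\PP$}, and we may condition on $\xi$ inside~\eqref{eq:expand}.

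Given $\xi$, a circuit $L\in\cL$ can occur only if $L=A\cup P$, where $A$ is a
nonempty set of arcs of $\xi$ and $P$ is a union of disjoint paths in $G_\xi$. Some
of these paths may be single vertices. Let $w(P)$ be the number of even subgraphs
of $G_\xi$ disjoint from $P$, divided by $|\Ev(G_\xi)|$. Now let $\sigma$ denote
fair signs on the components of $G_\xi\setminus P$, with $\sigma=0$ on $P$. Let
$\chi$ be the product of $\sigma$ over the ends of the arcs that are not in $A$.
Counting as in~\eqref{eq:sign}, we get
\[
 \PP_S[L\subset\omega\mid\xi]=w(P)\,\mathsf E\big[\chi\,\sigma(m_e)\sigma(n_{e'})\big].
\]
For a component $K$ of $G_\xi\setminus P$, let $f(K)$ be the sum of the $f_e$ over
the edges in $K$. Since $|\chi|\le1$,
\begin{equation}\label{eq:cond}
 \Big|\sum_{e,e'}f_e\overline{f_{e'}}\,\PP_S[L\subset\omega\mid\xi]\Big|
 =w(P)\,\Big|\mathsf E\Big[\chi\,\Big|\sum_K\sigma(K)f(K)\Big|^2\Big]\Big|
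 \le w(P)\sum_K|f(K)|^2=:\mathfrak m(P).
\end{equation}

Suppose that $A$ consists of $j$ arcs, and consider the plane graph $G_\xi\cup A$.
Each arc joins two points of the connected set $W$, so this graph has
$2^j|\Ev(G_\xi)|$ even subgraphs. In it, the circuit $A\cup P$ has probability
$2^{-j}w(P)$, and its complementary components are those of $G_\xi\setminus P$.
The vertices that support $f$ still have degree three. Applying~\eqref{eq:bessel}
in this graph gives
\begin{equation}\label{eq:closing}
  \sum_{P:\ A\cup P\text{ is a circuit}}\mathfrak m(P)\le2^j|f|^2 .
\end{equation}
The sum over the nonempty sets $A$ is at most $(3^k-1)|f|^2$, and we conclude by
averaging over $\xi$.
\end{proof}

Now let $B',B'^+,W',N'$ be a second collection of objects as above, with $B'$ of
the same side as $B$. Assume that the distance between $B^+$ and $B'^+$ is at
least this side.

\begin{lemma}\label{lem:two}
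If the dipole fields $f$ and $f'$ are supported in $B$ and $B'$ respectively, then
\[
 \sum_L\pi(L)\Big|\sum_Kf(L,K)\overline{f'(L,K)}\Big|^2
 \le\EE\big[3^{N+N'}\big]\,|f|^2|f'|^2 .
\]
\end{lemma}

\begin{proof}
Only the circuits that meet both $W$ and $W'$ contribute, and we restrict the sum
to them. For such a circuit, put $f(\sigma)=\sum_K\sigma(K)f(L,K)$, and define
$f'(\sigma)$ in the same way. The inner sum equals
$\mathsf E[f(\sigma)\overline{f'(\sigma)}]$. By Jensen's inequality, the left side
is at most
\[
  \sum_L\pi(L)\,\mathsf E\big[|f(\sigma)|^2|f'(\sigma)|^2\big].
\]
We expand this expression by~\eqref{eq:sign}. The set $S$ now consists of two
points on edges of $W$ and two points on edges of $W'$.

Remove $W\cup W'$ from $\omega$ as before, and let $\xi$ be the union of the
components that are not contained in $B^+\cup B'^+$. It has $k$ arcs, with
$2k\le N+N'$. The unexplored graph is a disjoint union of two graphs, $G_\xi$ in
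$B^+$ and $G'_\xi$ in $B'^+$. Since $S$ has an even number of points in each of
them, the law of $\xi$ again does not depend on $S$. Given $\xi$, the
configurations in the two graphs are independent. Therefore~\eqref{eq:cond}
applies to each of them separately, and a circuit $L=A\cup P\cup P'$ contributes
at most $\mathfrak m(P)\,\mathfrak m'(P')$.

Fix $A$. Suppose that its arcs have $2j$ ends in $W$ and $2j'$ ends in $W'$, so
that $j+j'=|A|$. The paths of $P$ pair the ends in $W$. If we prolong these paths
along the arcs until they first reach $\partial B^+$, we obtain disjoint curves in
a square, whose endpoints depend only on $A$. So there are at most $4^j$ possible
pairings for $P$, and likewise at most $4^{j'}$ for $P'$. Whether
$A\cup P\cup P'$ is a single circuit depends only on the two pairings.

Fix two pairings for which it is, and choose one $P'$ that realizes the second.
Then $A\cup P'$ consists of $j$ arcs with ends in $W$, which are otherwise
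disjoint from $G_\xi$. The proof of~\eqref{eq:closing} applies to these arcs. It
shows that the sum of $\mathfrak m(P)$, over all $P$ that realize the first
pairing, is at most $2^j|f|^2$. By symmetry, the corresponding sum of
$\mathfrak m'(P')$ is at most $2^{j'}|f'|^2$. The total contribution, given $\xi$,
is thus at most
\[
  \sum_A8^{|A|}\,|f|^2|f'|^2\le9^k|f|^2|f'|^2\le3^{N+N'}|f|^2|f'|^2 .\qedhere
\]
\end{proof}

\section{Microscopic circuits carry the whole norm}\label{sec:hom}

In this section we work with the homogeneous model, and limits are taken along the
sequence $\eps_n$ of Proposition~\ref{prop:transport}. The test function $\varphi$
is smooth and compactly supported, and we put
\[
  Y(\varphi)=Q(\varphi)-aV(\varphi).
\]
By~\eqref{eq:bessel} and Lemma~\ref{lem:geom}(ii), each of the fields
$U(\varphi),Q(\varphi),V(\varphi),Y(\varphi)$ satisfies $\EE\|\cdot\|^2\le C$.

\begin{lemma}\label{lem:large}
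For every $\delta>0$, we have $\EE\|Y(\varphi)\|^2_{>\delta}\to0$.
\end{lemma}

\begin{proof}
Fix $s>0$, much smaller than $\delta$. With a smooth partition of unity, write
$\varphi=\sum_i\varphi_i$. Here there are $O(s^{-2})$ terms,
$|\varphi_i|\le|\varphi|$, and $\varphi_i$ is supported in a square $B_i$ of side
$2s$ centred on $s\mathbb Z^2$. Put $Y_i=Y(\varphi_i)$. Call a pair $i,j$
\emph{far} if the two centres are at distance at least $10R_0^2s$. Each index
belongs to a bounded number of pairs that are not far, so
\begin{equation}\label{eq:split}
 \|Y(\varphi)\|_{>\delta}^2\le C\sum_i\|Y_i\|^2_{>\delta}
 +\sum_{i,j\text{ far}}\big|\langle Y_i,Y_j\rangle_{>\delta}\big| .
\end{equation}

Below we use Lemma~\ref{lem:rsw} for finitely many annuli, and we need the cells
to be small. Let $\mathcal A$ be the event, depending only on $X$, that all these
conditions hold. Then $\PP[\mathcal A]\to1$. On its complement we bound each term
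of~\eqref{eq:split} by~\eqref{eq:bessel}. This contributes $o(1)$ to the
expectation, because $|Y_i|^2$ is bounded in $L^2$.

A circuit of diameter larger than $\delta$ that meets $B_i$ leaves the concentric
square of side $\delta/2$. Lemmas~\ref{lem:one} and~\ref{lem:rsw} therefore give
\begin{equation}\label{eq:diag}
 \limsup\sum_i\EE\|Y_i\|^2_{>\delta}
 \le C(s/\delta)^\eta\limsup\sum_i\EE|Y_i|^2\le C(s/\delta)^\eta .
\end{equation}

Now fix a far pair, and write $B=B_i$. We have
$\langle Y_i,Y_j\rangle_{>\delta}=\EE[T\mid X]$, where
\[
  T=\sum_{L\subset\omega,\ \diam L>\delta}\ \sum_KY_i(L,K)\overline{Y_j(L,K)} .
\]
Let $\mathcal N$ be the number of nonzero terms in this double sum. We claim that,
on $\mathcal A$,
\begin{equation}\label{eq:count}
  \mathcal N\le N(B,R_0B)+N(R_0B,R_0^2B).
\end{equation}
Suppose that a circuit $L$ contributes $n\ge1$ terms. Then $L$, and each of the
$n$ components concerned, crosses the annulus $R_0^2B\setminus2B$. If $n=1$, we
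count one crossing of $L$. If $n\ge2$, choose a crossing in each of the
components. These crossings cut the annulus into $n$ sectors. A circuit of
$\Gamma$ that surrounds $R_0B$ inside $2R_0B$ traverses each sector from one side
to the other. The two sides lie in different components of $\Gamma\setminus L$, so
this circuit meets $L$ in each sector. From there $L$ must leave the sector,
through the inner or the outer boundary of the annulus. This gives $n$ disjoint
paths in $L$, each counted by one of the terms in~\eqref{eq:count}. Distinct
circuits of $\omega$ are disjoint, and the claim follows. In particular,
$\EE[\mathcal N^2;\mathcal A]\le C$.

Every label that contributes to $T$ has a rim that comes close to $B_j$. By
Proposition~\ref{prop:transport}, the maximum of $|Y_i|$ over these labels tends
to zero in probability. Since
\[
 |T|\le\max|Y_i|\cdot\mathcal N^{1/2}
 \Big(\sum_{L\subset\omega}\sum_K|Y_j(L,K)|^2\Big)^{1/2},
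\]
and the last two factors are tight, $T\to0$ in probability. On the other hand,
\[
 |T|^2\le\mathcal NJ,\qquad\text{where}\quad
 J=\sum_{L\subset\omega}\Big|\sum_KY_i(L,K)\overline{Y_j(L,K)}\Big|^2 .
\]
Lemmas~\ref{lem:two} and~\ref{lem:rsw} give
$\EE[J;\mathcal A]\le2\,\EE[|Y_i|^2|Y_j|^2]\le C$. By H\"older's inequality,
\[
 \EE\big[|T|^{4/3};\mathcal A\big]
 \le\EE[\mathcal N^2;\mathcal A]^{1/3}\,\EE[J;\mathcal A]^{2/3}\le C .
\]
Thus $T\mathbf 1_{\mathcal A}$ is uniformly integrable, and
$\EE|\langle Y_i,Y_j\rangle_{>\delta}|\to0$. We insert this and~\eqref{eq:diag}
in~\eqref{eq:split}, and let $s\to0$.
\end{proof}

On a small circuit, the test function can be replaced by a constant.

\begin{lemma}\label{lem:small}
Let $\eps\le\delta\le1$. We have
\[
  \EE\big\|Q(\varphi)-\varphi(z_L)Q(1)\big\|^2_{\le\delta}\le C\delta^2
  \qquad\text{and}\qquad
  \EE\|V(\varphi)\|^2_{\le\delta}\le C\delta^2 .
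\]
\end{lemma}

\begin{proof}
Tile the plane by squares $B$ of side $\delta$, with centres $z_B$. If
$\diam L\le\delta$ and $z_L\in B$, then $L\subset3B$. On the labels of such a
circuit,
\[
 Q(\varphi)-\varphi(z_L)Q(1)=Q\big((\varphi-\varphi(z_B))\mathbf 1_{3B}\big)
 +\big(\varphi(z_B)-\varphi(z_L)\big)Q(\mathbf 1_{3B}).
\]
By~\eqref{eq:bessel} and Lemma~\ref{lem:geom}(ii), each square contributes at most
$C\delta^4$, and only $O(\delta^{-2})$ squares contribute. The same argument
applies to $V$, for which $V(1)=0$.
\end{proof}

\begin{lemma}\label{lem:azero}
The constant $a$ is equal to $0$.
\end{lemma}

\begin{proof}
Let $h\not\equiv0$ be real, smooth and compactly supported. We take
$\varphi=\partial h/\partial z$ and drop it from the notation. By the two previous
lemmas, $V$ is negligible on small circuits and $Y$ on large ones. Splitting the
scalar products at an arbitrary $\delta$, we obtain
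\[
  \EE\langle V,Y\rangle\to0\qquad\text{and}\qquad\EE\langle V,\overline Y\rangle\to0 .
\]
We also have $\EE\langle Y,\overline Y\rangle\to0$. Indeed, by the same lemmas,
this quantity differs by $O(\delta)+o(1)$ from
\[
  \EE\sum_{\diam L\le\delta}\pi(L)\,\varphi(z_L)^2\sum_KQ(1)(L,K)^2 ,
\]
and the sum is absolutely integrable. By stationarity its expectation is a
constant times $\int\varphi^2$. The constant is zero, because a rotation of angle
$\theta$ preserves the law of the tiling and multiplies $Q(1)^2$ by
$e^{2i\theta}$.

The same rotation multiplies $\alpha_t\beta_t$ by $e^{2i\theta}$, and the Delaunay
triangles tile the plane. Hence Proposition~\ref{prop:orth} gives
\begin{align*}
 \EE\langle U,\overline Q\rangle&=\tfrac34\,\EE\sum_t\varphi(t)^2\alpha_t\beta_t=0,\\
 \EE\|U\|^2-\EE\|Q\|^2&=\tfrac34\,\EE\sum_t|\varphi(t)|^2\big(|\alpha_t|^2-|\beta_t|^2\big)
 =\sqrt3\int|\varphi|^2 .
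\end{align*}
Substituting $Q=aV+Y$ and $U=(1-a)V-Y$, we find
\begin{equation}\label{eq:alg}
 a(1-a)\,\EE\langle V,\overline V\rangle\to0,\qquad
 \big(|1-a|^2-|a|^2\big)\,\EE\|V\|^2\to\sqrt3\int|\varphi|^2>0 .
\end{equation}
The second limit shows that $a\ne1$, and that $\EE\|V\|^2$ stays away from zero.

Finally, $V$ is almost purely imaginary. If $d_{t,j}=v'-v$, then
\[
  2\Re\big(\varphi(t)d_{t,j}\big)=h(v')-h(v)+O(r_v^2+r_{v'}^2).
\]
The dipole field with coefficients $h(v')-h(v)$ vanishes on every label, since the
two ends of each edge carry opposite coefficients. By~\eqref{eq:bessel} and
Lemma~\ref{lem:geom}(ii), it follows that $\EE\|\Re V\|^2=O(\eps^2)$. Thus
$\EE\langle V,\overline V\rangle=-\EE\|V\|^2+o(1)$, and the first limit
in~\eqref{eq:alg} forces $a=0$.
\end{proof}

\begin{proposition}\label{prop:mic}
We have $\kappa_{\rm mic}\ge\kappa_{\rm tot}$.
\end{proposition}

\begin{proof}
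Take $\varphi$ with $\int|\varphi|^2=1$. By Proposition~\ref{prop:orth},
$\EE\|Q(\varphi)\|^2=\kappa_{\rm tot}$. Since $a=0$, Lemma~\ref{lem:large} shows
that the circuits of diameter larger than $\delta$ contribute $o(1)$ to this
quantity. By stationarity,
$\EE\|\varphi(z_L)Q(1)\|^2_{\le\delta}\le\kappa_{\rm mic}$. So
Lemma~\ref{lem:small} gives
$\sqrt{\kappa_{\rm tot}}\le\sqrt{\kappa_{\rm mic}}+C\delta$ for every small
$\delta$.
\end{proof}

\noindent\textbf{Comment.} Proposition~\ref{prop:mic} is all that we retain from
Sections~\ref{sec:dec} and~\ref{sec:hom}. It involves no scaling limit and no
subsequence: it compares two expectations for the Poisson--Voronoi tiling of
intensity one. This is why it can be carried over to a model that resembles this
tiling only at the microscopic scale.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We return to a general surface and a general density. We first work in an
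isothermal chart containing $\overline\DD$, on the event $\cG$.

Let $\Delta$ be the union of the cells that meet $\overline\DD$, with its holes
filled in. Since $\Gamma$ has degree three, $\Delta$ is a closed disc bounded by a
circuit. For an angle $\theta$, let $y(\theta)$ be the first point of
$\partial\Delta$ on the ray of angle $\theta$ from the origin. Let $e(\theta)$ be
an edge of $\partial\Delta$ that contains it. The points $y(\theta)$ are in cyclic
order, because the segments joining them to the origin lie in $\Delta$ and meet
only at the origin.

The arc of $\partial\Delta$ from $y(\theta)$ to $y(\theta')$ lies within distance
$O(\max r_v)$ of the corresponding arc of $\partial\DD$. Indeed, each of its points
belongs to a cell of $\Delta$ that meets $\overline\DD$. Inside this cell it can be
joined either to that arc of $\partial\DD$, or to one of the two radial segments
between $\partial\DD$ and $\partial\Delta$.

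Fix three angles $\theta_0,\theta_1,\theta_2$ in counterclockwise order, with
indices modulo three. Let $G$ be the part of $\Gamma$ in $\Delta$, together with an
exterior vertex $t_0$ and three new edges $e_0,e_1,e_2$. The edge $e_j$ joins $t_0$
to the midpoint of $e(\theta_j)$, which becomes a vertex. The faces of $G$ are the
cells of $\Delta$ and three exterior faces. We call $O_j$ the exterior face along
the arc from $\theta_{j+1}$ to $\theta_{j+2}$. The edges $e_j$ are in clockwise
order around $t_0$, so $Z_{t_0}=\sum_j\bar\tau^jH_{e_j}$.

For an edge $e$ in $\Delta$, define
\[
 h_j(e)=4\sum_{L\ni t_0}\pi(L)\,
 \mathbf 1\{e\text{ and }e_j\text{ lie in the same component of }G\setminus L\}
\]
and
\[
 F(e)=\sum_j\tau^jh_j(e)=4\langle H_e,Z_{t_0}\rangle .
\]
This is Smirnov's observable, in the form of~\cite{KS21}. For a vertex $t\ne t_0$,
let $\nabla_t$ be the largest value of $|F(e)-F(e')|$ over the edges $e,e'$ of
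$\Delta$ at $t$. Let $\mathbb T$ be the closed triangle with vertices
$1,\tau,\tau^2$.

\begin{lemma}\label{lem:obs}
The observable has the following properties.
\begin{enumerate}[(i)]
\item We have $h_0+h_1+h_2=1$, so $F$ takes its values in $\mathbb T$. If $e$
borders $O_j$, then $F(e)$ lies on the side $[\tau^{j+1},\tau^{j+2}]$.
\item We have $\sum_t\nabla_t^2\le16$.
\item Let $e$ border $O_1$. Then $h_0(e)$ is at most the probability, given $X$,
that a chain of black cells of $\Delta$ joins the arc of $\partial\Delta$ from
$e_2$ to $e$ to the arc from $e_0$ to $e_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $m$ be a point inside $e$. Under $\PP_{\{m,t_0\}}$, the vertex $t_0$ has
degree three with probability $1/4$. In that case the path from $m$ reaches $t_0$
through some edge $e_j$, and the two other edges belong to a circuit. Toggling a
short segment of $e_j$ and using~\eqref{eq:sign}, we see that this happens with
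probability $h_j(e)/4$. Hence the $h_j(e)$ sum to one. A circuit through $e_{j+1}$
and $e_{j+2}$ separates $O_j$ from $e_j$, so $h_j(e)=0$ when $e$ borders $O_j$.

(ii) At a vertex of degree two, $\nabla_t=0$. At a vertex $t\neq t_0$ of degree
three, extend the formula $F(e)=4\langle H_e,Z_{t_0}\rangle$ to all three edges.
Then
\[
 \sum_k\tau^kF(e_{t,k})=4\langle Z_t,Z_{t_0}\rangle=0,\qquad
 \sum_k\bar\tau^kF(e_{t,k})=4\langle\overline{Z_t},Z_{t_0}\rangle .
\]
It follows that $\nabla_t\le4|\langle\overline{Z_t},Z_{t_0}\rangle|$. The vectors
$\overline{Z_t}$ are orthogonal, and they and $Z_{t_0}$ have norm at most one. We
conclude by Bessel's inequality.

(iii) Colour $O_0$ white and $O_1,O_2$ black, and colour the cells by fair coins.
Let $L$ be the interface through $t_0$. Then $h_0(e)$ is the probability that $e$
and $e_0$ lie in the same component of $G\setminus L$. Assume that they do. Follow
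$L$, leaving $t_0$ through $e_2$, and let $y$ be the last point of
$\partial\Delta\cap\partial O_1$ that it visits. If $y$ were between $e$ and $e_0$,
then $L$ up to $y$, closed by a curve inside $O_1$, would separate $e$ from $e_0$.
So $y$ lies between $e_2$ and $e$. The cells on the black side of $L$, from $y$
until $L$ next touches $O_2$, form the required chain.
\end{proof}

The next lemma is where the inhomogeneous model is compared with the homogeneous
one.

\begin{lemma}\label{lem:transfer}
For every smooth $\varphi$ with compact support in $\DD$, we have
$\langle Q(\varphi),Z_{t_0}\rangle\to0$ in probability.
\end{lemma}

\begin{proof}
Write $B_x=x+[0,\eps]^2$. By Proposition~\ref{prop:orth},
\[
 \EE\big[\|Q(\varphi)\|^2;\cG\big]\le
 \int\EE\Big[\frac3{4\eps^2}\sum_{t\in B_x}|\varphi(t)\beta_t|^2;\,\cG\Big]dx .
\]
By Lemma~\ref{lem:geom}(ii), the variable inside the expectation is bounded in
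$L^2$, uniformly in $x$. By Lemma~\ref{lem:geom}(iii), it converges in law for
almost every $x$. The limit has mean $\kappa_{\rm tot}|\varphi(x)|^2$, because
$\kappa_{\rm tot}$ does not depend on the intensity. Dominated convergence gives
\begin{equation}\label{eq:upper}
 \limsup_{\eps\to0}\EE\big[\|Q(\varphi)\|^2;\cG\big]\le\kappa_{\rm tot}\int|\varphi|^2 .
\end{equation}

Let $\cL$ be the family of circuits that avoid $t_0$. We have
\[
 \EE\big[\|Q(\varphi)\|_\cL^2;\cG\big]\ge\int_\DD\EE\Big[\eps^{-2}
 \sum_{L\in\cL:\,z_L\in B_x}\pi(L)\sum_K|Q(\varphi)(L,K)|^2;\,\cG\Big]dx .
\]
Fix $x$ as in Lemma~\ref{lem:geom}(iii), and consider a circuit of the limiting
tiling whose barycentre lies in $(0,1)^2$. With probability tending to one, it
corresponds to a circuit $L\in\cL$ with $z_L\in B_x$. By locality, the two circuits
have the same probability and the same labels, and $\eps^{-1}Q(\varphi)$ converges
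on these labels to $\varphi(x)Q(1)$. All the terms are nonnegative, so Fatou's
lemma gives
\begin{equation}\label{eq:lower}
 \liminf_{\eps\to0}\EE\big[\|Q(\varphi)\|_\cL^2;\cG\big]\ge\kappa_{\rm mic}\int|\varphi|^2 .
\end{equation}

By~\eqref{eq:upper}, \eqref{eq:lower} and Proposition~\ref{prop:mic}, we obtain
$\EE[\|Q(\varphi)\|^2_{\cL^c};\cG]\to0$. The vector $Z_{t_0}$ vanishes on $\cL$ and
has norm at most one, so the Cauchy--Schwarz inequality concludes the proof.
\end{proof}

Let $\Phi$ be the conformal map from $\DD$ onto the interior of $\mathbb T$ with
$\Phi(e^{i\theta_j})=\tau^j$.

\begin{lemma}\label{lem:conv}
We have $\int_0^{2\pi}|F(e(\theta))-\Phi(e^{i\theta})|\,d\theta\to0$ in probability.
\end{lemma}

\begin{proof}
We claim that it suffices to prove convergence along a deterministic sequence of
tilings with the following properties, where $v$ ranges over the cells of
$\Delta$.
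\begin{enumerate}[(a)]
\item $\max_v\ell_v\to0$.
\item There is $C_0$ such that, for each dyadic $\delta\le1$, the sum of
$\ell_v^2$ over the cells meeting $\{|z|\ge1-\delta\}$ is eventually at most
$C_0\sqrt\delta$.
\item $\langle Q(\varphi),Z_{t_0}\rangle\to0$ for all $\varphi$ in a countable
$C^1$-dense family of test functions on $\DD$.
\end{enumerate}
Indeed, (a) and (c) hold in probability. By Lemma~\ref{lem:geom}(ii) and Markov's
inequality, the bound in (b) holds for all dyadic $\delta\ge\sqrt\eps$ at once with
probability at least $1-C/C_0-o(1)$. If the lemma failed, we could therefore take
$C_0$ large and select a sequence satisfying (a)--(c) along which the integral
stays away from zero.

Choose an edge of each cell $v$, and let $F_v$ be the value of $F$ on it. Let
$\widetilde F$ be the function equal to $F_v$ on $v$. The oscillation of $F$ on the
edges of $v$ is at most $\osc_v:=\sum_{t\in\partial v}\nabla_t$. By
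Lemma~\ref{lem:obs}(ii) and the Cauchy--Schwarz inequality, every family of cells
satisfies
\begin{equation}\label{eq:osc}
  \sum_vr_v\osc_v\le C\Big(\sum_v\ell_v^2\Big)^{1/2}.
\end{equation}

\smallskip\noindent\emph{Compactness.}
The values of $\widetilde F$ at the ends of a segment in $\Delta$ differ by at most
$2\sum\osc_v$, where the sum is over the cells that meet the segment. The set of
$z$ for which $[z,z+w]$ meets $v$ has area at most $Cr_v(|w|+r_v)$.
By~\eqref{eq:osc} and (b), on compact subsets of $\DD$ and for small $w$,
\[
  \int|\widetilde F(z+w)-\widetilde F(z)|\le C\big(|w|+\max_vr_v\big).
\]
The Kolmogorov--Riesz theorem then shows that every subsequence has a further
subsequence along which $\widetilde F$ converges in $L^1(\DD)$. Let
$F_\infty:\DD\to\mathbb T$ be such a limit.

\smallskip\noindent\emph{Holomorphy.}
Let $\varphi$ be as in (c). Since $\langle U(\varphi),Z_{t_0}\rangle=0$, we have
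\[
 I:=\sum_t\varphi(t)\sum_jd_{t,j}F(e_{t,j})=4\langle V(\varphi),Z_{t_0}\rangle
 =4\langle Q(\varphi),Z_{t_0}\rangle\to0 .
\]
For a vertex $t$ of a cell $v$, let $e^-$ and $e^+$ be the edges that come before
and after $t$ on $\partial v$, oriented counterclockwise. Grouping the terms by
nucleus gives
\[
  \sum_jd_{t,j}F(e_{t,j})=\sum_{v\ni t}(v-t)\big(F(e^-)-F(e^+)\big).
\]
Now replace $\varphi(t)$ by $\varphi(v)$, and sum by parts around each cell,
regarding $F$ as constant on each edge. We get
\begin{align*}
 I&=-\sum_v\varphi(v)\oint_{\partial v}(F-F_v)\,dz+o(1)
   =-\sum_v\oint_{\partial v}\varphi\,(F-F_v)\,dz+o(1)\\
  &=\sum_vF_v\oint_{\partial v}\varphi\,dz+o(1)
   =2i\int\widetilde F\,\bar\partial\varphi+o(1).
\end{align*}
The errors are at most $C\sum_v\ell_vr_v\osc_v$, which tends to zero by (a), (b)
and~\eqref{eq:osc}. In the third equality we used that each edge is traversed once
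in each direction, and in the fourth we used Stokes' formula. Hence
$\int F_\infty\,\bar\partial\varphi=0$, and $F_\infty$ is holomorphic.

\smallskip\noindent\emph{Boundary values.}
Let $\delta\le1/2$ be dyadic and $1-\delta\le r<1$. The set of angles for which the
segment from $re^{i\theta}$ to $y(\theta)$ meets a cell $v$ has measure at most
$Cr_v$. It is empty unless $v$ meets $\{|z|\ge1-\delta\}$. By~\eqref{eq:osc} and
(b), eventually
\[
 \int_0^{2\pi}\big|F(e(\theta))-\widetilde F(re^{i\theta})\big|\,d\theta\le C\delta^{1/4}.
\]
Average over $r\in[1-\delta,1-\delta/2]$, pass to the limit along the subsequence,
and let $\delta\to0$. The bounded holomorphic function $F_\infty$ has radial limits
almost everywhere, and we find that $F(e(\theta))$ converges to them in
$L^1(d\theta)$. By Lemma~\ref{lem:obs}(i), these limits lie on
$[\tau^{j+1},\tau^{j+2}]$ for almost every $\theta$ between $\theta_{j+1}$ and
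$\theta_{j+2}$.

\smallskip\noindent\emph{Identification.}
The map $\Psi=F_\infty\circ\Phi^{-1}$ is holomorphic from the interior of
$\mathbb T$ to $\mathbb T$, and almost all its boundary values on each side lie on
that side. By Schwarz reflection it extends to the plane minus the vertices of the
tiling generated by $\mathbb T$, and it maps each triangle of this tiling into
itself. So $\Psi(z)-z$ is bounded. It extends to an entire function, and is
therefore constant. The constant is parallel to all three sides, hence it is zero.
Thus $F_\infty=\Phi$ for every subsequential limit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By the Schoenflies theorem, there is a homeomorphism $\Theta$ from a neighbourhood
of $[-1,1]^2$ onto a neighbourhood of $\overline D$ that maps the square onto
$\overline D$, and its left and right sides onto the arcs $x_1x_2$ and $x_3x_4$.
For small $s>0$, let $D_s$ be the image of the longer and narrower rectangle
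$(-1-s,1+s)\times(-1+s,1-s)$, marked at its corners. By Rad\'o's theorem on the
convergence of Riemann maps~\cite[Chapter~2]{Pom92}, $\Cardy(D_s)\to\Cardy(D)$ as
$s\to0$.

Fix $s$, and let $\psi$ map $\DD$ conformally onto $D_s$. Let
$\theta_2,\theta_*,\theta_0,\theta_1$ be the angles that correspond to the four
marked points, in this order. After a reflection of the chart if necessary, they
are counterclockwise. For $r<1$, the map $z\mapsto\psi(rz)$ defines an isothermal
chart containing $\overline\DD$, and we apply the preceding lemmas in this chart.

Take $r$ close to $1$, and let $\mathcal I$ be a short interval around $\theta_*$.
For $\theta\in\mathcal I$ and small $\eps$, consider a chain of black cells as in
Lemma~\ref{lem:obs}(iii) with $e=e(\theta)$. It contains a path that meets no white
cell. Under $\Theta^{-1}$, this path stays in the strip $\mathbb R\times(-1,1)$ and
goes from the left of the square to its right. So the chain implies $\Cross(D)$.
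Since $h_0=(1+2\Re F)/3$, Lemma~\ref{lem:conv} gives
\[
 \PP[\Cross(D)\mid X]\ \ge\ \frac1{|\mathcal I|}\int_{\mathcal I}h_0(e(\theta))\,d\theta
 \ \longrightarrow\ \frac1{|\mathcal I|}\int_{\mathcal I}\frac{1+2\Re\Phi(e^{i\theta})}3\,d\theta
\]
in probability. The last integrand is continuous. At $\theta_*$ it equals
$|\Phi(e^{i\theta_*})-\tau^2|/|1-\tau^2|=\Cardy(D_s)$. Letting $\mathcal I$ shrink
and then $s\to0$, we conclude that for every $\gamma>0$, with probability tending
to one,
\[
  \PP[\Cross(D)\mid X]\ge\Cardy(D)-\gamma .
\]

Now apply the same argument to the white cells and to the quad
$(D;x_2,x_3,x_4,x_1)$, whose Cardy value is $1-\Cardy(D)$. The white path that it
produces meets no black cell, and so excludes $\Cross(D)$. This gives the matching
upper bound.
\end{proof}

\section{Proof of Theorem~\ref{thm:off}}\label{sec:off}

It suffices to show that, for $1/2<p<1$, a black crossing as in the previous proof
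exists with probability tending to one. The case $p<1/2$ follows by exchanging the
colours and the two pairs of arcs. We write $\PP_p$ for the law of the colours
given $X$.

Keep the chart of the previous proof. Let $\mathcal C$ be the event of
Lemma~\ref{lem:obs}(iii) for $e=e(\theta)$, where $\theta$ is the endpoint of
$\mathcal I$ farther from $\theta_2$. This event is increasing and implies
$\Cross(D)$. We have shown that $\PP_{1/2}[\mathcal C]\ge c>0$ with probability
tending to one.

If a cell is pivotal for $\mathcal C$, then chains of white cells join it to each
of the two remaining arcs of $\partial\Delta$. These arcs are at positive distance
from each other. So a white chain of diameter at least $c'>0$ starts next to the
cell. The probability of this event is decreasing in $p$.

At $p=1/2$, Theorem~\ref{thm:main} applies to rectangles of the chart, and their
Cardy values depend only on the aspect ratio. By Harris' inequality, with
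probability tending to one, each annulus in any fixed finite family of small dyadic
annuli contains a black circuit with conditional probability bounded below by an
absolute constant. Cover $\overline\DD$ by small squares, and surround each of them
by many well separated annuli. This shows that the quantity
\[
  m=\sup_{p'\ge1/2}\ \max_v\ \PP_{p'}[v\text{ is pivotal for }\mathcal C]
\]
tends to zero in probability. Talagrand's inequality~\cite{Tal94} gives, for
$p'\in[1/2,p]$,
\[
 \frac{d}{dp'}\PP_{p'}[\mathcal C]\ge
 c''\,\PP_{p'}[\mathcal C]\big(1-\PP_{p'}[\mathcal C]\big)\log\frac1m ,
\]
with a constant $c''>0$. Integrating from $1/2$ to $p$, we obtain
$\PP_p[\mathcal C]\to1$ in probability. \qed

\end{document}
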